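\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb C\mathbb P}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title{Linear convexity and bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all biholomorphic maps of an irreducible bounded symmetric domain
$D$ of rank at least two onto a domain which has a supporting complex
hyperplane at each boundary point. Unless $D$ is a Lie ball, the image is
projectively equivalent to the Harish-Chandra realization or to one of its
Cayley transforms. This extends the rigidity theorem of Mok and Tsai from
convex domains to $\C$-convex and linearly convex ones, with no assumption
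of boundedness or regularity. Lie balls have exactly one further family of
realizations, obtained by projecting the quadric from a point outside it.
The proof rests on a Koebe-type estimate for simply connected, weakly
linearly convex domains. It also shows that every local biholomorphism of
$D$ with invariantly bounded pre-Schwarzian derivative is injective.
\end{abstract}

\maketitle

\section{Introduction}

By the Riemann mapping theorem, every convex domain in $\C$ other than the
plane is a realization of the unit disc. The unit ball of $\C^n$ also has an
infinite dimensional family of convex realizations. Symmetric domains of
higher rank behave differently. Suffridge \cite{Su} proved in 1970 that a
biholomorphism of the polydisc onto a convex domain is, up to an affine map,
a product of maps of one variable. In 1992 Mok and Tsai \cite{MT} treated
the irreducible domains of rank at least two: every biholomorphism onto a
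convex domain is, up to automorphisms of the source and affine maps of the
target, the Harish-Chandra embedding or a (possibly partial) Cayley
transform.

In this paper we decide what remains of the Mok--Tsai theorem when convexity
is replaced by its complex counterparts \cite{APS,Ho}. A domain
$\Omega\subset\C^n$ is {\it $\C$-convex} if its non-empty intersections with
complex lines are connected and simply connected, and {\it linearly convex}
if its complement is a union of complex hyperplanes. It is {\it weakly
linearly convex} if each boundary point lies on a complex hyperplane missing
$\Omega$. Convexity implies the first property and each property implies the
next. All three are preserved by projective transformations which keep the
domain in $\C^n$. Zimmer \cite{Zi} has argued that this makes $\C$-convexity
the natural setting for projective rigidity, and has proved an analogue of
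Frankel's theorem \cite{Fr} for projective actions on $\C$-convex domains
with $C^1$ boundary. These classes are larger than the convex one even up to
biholomorphism \cite{NPZ1}. We know of no earlier classification of the
realizations of higher rank domains in any of them.

Let $D\subset\C^n$ be an irreducible bounded symmetric domain in its
Harish-Chandra realization. It is the unit ball of a norm $\|\cdot\|$, and
each $a\in\C^n$ determines a birational map $z\mapsto z^a$, the {\it
quasi-inverse} \cite{Lo}. For domains of matrices, $z^a=z(1-a^*z)^{-1}$. We
call $D$ a {\it Lie ball} if $n\geq3$ and, in suitable linear coordinates,
$$D=\{z:\ 2|z|^2<1+|q(z)|^2<2\},\qquad q(z)=z\cdot z=z_1^2+\dots+z_n^2 .$$
The {\it pre-Schwarzian derivative} of a local biholomorphism $F$ is the
symmetric bilinear map
$$\Gamma_F(z)=dF(z)^{-1}d^2F(z):\C^n\times\C^n\to\C^n.$$
As in the theory of linearly invariant families \cite{PS,Po}, we say that
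$F:D\to\C^n$ has {\it finite order} if the tensors $\Gamma_{F\circ g}(0)$,
$g\in\Aut D$, form a bounded set. On the disc this means that
$(1-|z|^2)F''/F'$ is bounded. Throughout, $w\in\C^n$ is identified with
$[1:w]\in\CP^n$.

\begin{thm}\label{main}
Let $D\subset\C^n$ be an irreducible bounded symmetric domain of rank at
least two. For a local biholomorphism $F:D\to\C^n$, the following three
conditions are equivalent.
\begin{enumerate}
\item[(1)] $F$ is injective and $F(D)$ is weakly linearly convex.
\item[(2)] $F$ has finite order.
\item[(3)] $F=M\circ\Phi$, where $M$ is a projective transformation and
either
\begin{enumerate}
\item[(a)] $\Phi(z)=z^a$ with $\|a\|\leq1$, or
\item[(b)] $D$ is a Lie ball and $\Phi(z)=[\,1-c\,q(z):z+q(z)b\,]$, where
$b\in\C^n$, $c\in\C$, $c\neq q(b)$, and $1+2b\cdot z+c\,q(z)$ has no zero
in $D$.
\end{enumerate}
\end{enumerate}
In case {\rm (a)} the domain $\Phi(D)$ is convex.
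\end{thm}

Case (b) includes bounded $\C$-convex domains which are not projectively
equivalent to any convex domain (Example \ref{lie}). The theorem is false in
rank one and for polydiscs (Example \ref{rankone}), and supporting
hyperplanes cannot be replaced by supporting quadrics (Example
\ref{quadric}). Two consequences are worth recording.

\begin{corollary}\label{rigid}
Let $D$ be irreducible of rank at least two and not a Lie ball. Every weakly
linearly convex domain biholomorphic to $D$, and in particular every
$\C$-convex one, is projectively equivalent to $D$ or to one of its Cayley
transforms.
\end{corollary}

\noindent Indeed, Theorem \ref{main} makes the domain projectively
equivalent to a convex one, to which \cite{MT} applies.

\begin{corollary}\label{injective}
On an irreducible bounded symmetric domain of rank at least two, every local
biholomorphism of finite order into $\C^n$ is rational and injective.
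\end{corollary}

\noindent This should be compared with Becker's univalence criterion on the
disc \cite{Be}, where the bound on the pre-Schwarzian derivative has to be
small. In higher rank any bound will do.

The analytic part of the proof is the following version of the bound on the
second coefficient of a univalent function.

\begin{thm}\label{koebe}
Let $U\subset\C^n$ be a bounded simply connected domain containing $0$. The
tensors $\Gamma_F(0)$, where $F:U\to\C^n$ runs over the injective
holomorphic maps with weakly linearly convex image, form a bounded set.
\end{thm}

For $\C$-convex images, estimates of this kind come from the Koebe theorem
in one variable, because linear images of $\C$-convex domains in $\C$ are
simply connected (compare \cite{BN,NPZ2}). That property is not available
here. We use the normalization familiar from those papers and from
\cite{Fr}, and then argue topologically: if the omitted hyperplanes split
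into two independent families, the image would contain a non-contractible
circle. Since they do not split, a Jacobian estimate in the manner of Cartan
\cite{Ca} and Carlson--Griffiths \cite{CG}, with weights as in Nochka
\cite{No}, gives compactness. The rigidity then follows from the maximum
principle. Working along minimal discs is an idea of Mok and Tsai, and the
use of the cone of their tangent directions follows Ochiai \cite{Oc} and
Hwang--Mok \cite{HM}.

Section two deduces Theorem \ref{main} from Theorem \ref{koebe} and contains
the examples. Theorem \ref{koebe} is proved in section three.

\section{The rigidity argument and examples}

We take Theorem \ref{koebe} for granted in this section. Write $V=\C^n$ and
let $r\geq2$ be the rank of $D$. We need the following standard properties
of the Jordan triple structure of $V$, for which we refer to \cite{Lo,Mo}.

\begin{fact}\label{jordan}
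\begin{enumerate}
\item[(a)] Each tripotent $e$ has a Peirce decomposition
$V=V_2(e)\oplus V_1(e)\oplus V_0(e)$, orthogonal for a fixed Hermitian
product. A tripotent $e\neq0$ is minimal if $V_2(e)=\C e$. Two tripotents
$e,e'$ are orthogonal if $e'\in V_0(e)$, and this relation is symmetric.
Every $a\in V$ can be written as $\sum_{j=1}^r s_je_j$, with mutually
orthogonal minimal tripotents $e_j$ and $s_1\geq\dots\geq s_r\geq0$. For
$z=\sum z_je_j$ we then have
$$\|z\|=\max_j|z_j|,\qquad z^a=\sum_j\frac{z_j}{1-s_jz_j}\,e_j .$$
\item[(b)] The map $z\mapsto z^a$ is tangent to the identity at $0$, is
holomorphic where $\|z\|\|a\|<1$, and satisfies $(tz)^a=t\,z^{ta}$ for
$t>0$. For $a\in D$ there is an automorphism $g_a(z)=a+B_a(z^{-a})$ of $D$,
with $B_a$ linear and invertible. If $a=\zeta e$ for a tripotent $e$, then
$B_a$ is multiplication by $(1-|\zeta|^2)^{j/2}$ on $V_j(e)$.
\item[(c)] The non-zero multiples of minimal tripotents form a closed
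complex submanifold $\mathcal C$ of $V-\{0\}$ which spans $V$. It is
preserved by the differentials of automorphisms of $D$. Its tangent space at
a minimal tripotent $e$ is $T_e=V_2(e)\oplus V_1(e)$. It is the orbit of
highest weight vectors, so by the Borel--Weil theorem every holomorphic
function on $\mathcal C$ which is homogeneous of degree one is the
restriction of a linear form.
\item[(d)] For a minimal tripotent $e$, the triple $V_0(e)$ is irreducible
of rank $r-1$. In particular, the minimal tripotents in $V_0(e)$ form a
connected set which spans $V_0(e)$. We have $\dim V_0(e)=1$ if and only if
$D$ is a Lie ball.
\end{enumerate}
\end{fact}

By a theorem of Ochiai \cite{Oc} (see also \cite{HM}), a germ of
biholomorphism which preserves the cones $\mathcal C$ extends to an
automorphism of the compact dual of $D$. The automorphisms tangent to the
identity at $0$ are the quasi-inverses \cite[\S8]{Lo}, so the theorem takes
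the following form.

\begin{fact}\label{ochiai}
Let $G$ be a holomorphic germ with $G(0)=0$, $dG(0)=I$ and
$dG(z)\,\mathcal C=\mathcal C$ for all $z$ near $0$. Then $G(z)=z^a$ for
some $a\in V$.
\end{fact}

The tensor $\Gamma_F$ does not change when $F$ is followed by an affine map.
For $g\in\Aut D$ and $A=dg(0)$, put
$$(g^*\Gamma_F)(u,v)=A^{-1}\,\Gamma_F(g(0))(Au,Av).$$
The chain rule reads
\begin{equation}\label{chain}
g^*\Gamma_F=\Gamma_{F\circ g}(0)-\Gamma_g(0).
\end{equation}
The last term is bounded by Theorem \ref{koebe}, since $D$ is convex. Thus
$F$ has finite order exactly when the tensors $g^*\Gamma_F$ are bounded. The
strength of this condition can already be seen on the bidisc.

\begin{example}\label{bidisc}
Let $\Delta$ be the unit disc. A local biholomorphism
$F:\Delta^2\to\C^2$ of finite order maps each disc $\{\zeta\}\times\Delta$
into a complex line.
\end{example}

\begin{proof}
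Let $\gamma$ be the first component of $\Gamma_F(\partial_2,\partial_2)$.
There is an automorphism $g$ with $g(0)=(\zeta,w)$ whose differential at $0$
is diagonal, with entries $1-|\zeta|^2$ and $1-|w|^2$. Boundedness of
$g^*\Gamma_F$ gives $\gamma(\zeta,w)=O(1-|\zeta|^2)$ for fixed $w$, and so
$\gamma=0$ by the maximum principle. Hence $\partial_2^2F$ is everywhere
proportional to $\partial_2F$.
\end{proof}

An irreducible domain has a continuous family of such directions, and
together they determine $F$. The Lie ball will need a separate computation,
for which we fix some notation. Its minimal tripotents are the vectors with
$q(e)=0$ and $|e|^2=\frac12$. We have $V_0(e)=\C\bar e$ and
\begin{equation}\label{lieinverse}
z^a=\frac{z-q(z)\bar a}{N(z,a)},\qquad
N(z,a)=1-2z\cdot\bar a+q(z)\overline{q(a)},
\end{equation}
where $N(z,a)\neq0$ if $\|z\|\|a\|<1$. Let $\mathcal Q$ be the space of
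polynomials $h=h_0+h_1\cdot z+h_2\,q(z)$, with the non-degenerate bilinear
form
$$(h,h')=h_1\cdot h_1'-2h_0h_2'-2h_2h_0'.$$
The polynomials $q_w(z)=q(z-w)$ belong to $\mathcal Q$ and satisfy
\begin{equation}\label{evaluation}
(h,q_w)=-2h(w).
\end{equation}
The map $w\mapsto[q_w]$ embeds $\C^n$ in the quadric $(h,h)=0$, which is the
compact dual of $D$. Automorphisms and Cayley transforms of $D$ are induced
by orthogonal transformations of $\mathcal Q$. If
\begin{equation}\label{p}
p(z)=1+2b\cdot z+c\,q(z),
\end{equation}
then $(p,p)=4(q(b)-c)$, and the polynomials $1-cq$ and $z_j+b_jq$ form a
basis of $p^\perp$. So the map $\Phi$ in (3b) is the projection of the
quadric from the point $[p]$.

\vskip10pt\noindent{\bf Proof of Theorem \ref{main}}\vskip5pt

If (1) holds, then Theorem \ref{koebe} applies to all the maps $F\circ g$,
and this is (2). We now assume (2) and prove (3) in three steps. Normalize
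$F(0)=0$, $dF(0)=I$, and write $\Gamma=\Gamma_F$.

\vskip5pt\noindent{\it Step 1: the pointwise form of $\Gamma$.}
Let $e$ be a minimal tripotent, let $\pi_k$ be the projection onto $V_k(e)$,
and take $u\in V_i(e)$, $v\in V_j(e)$. By Fact \ref{jordan}(b),
\begin{equation}\label{weights}
\pi_k\,\Gamma(\zeta e)(u,v)
=(1-|\zeta|^2)^{(k-i-j)/2}\,\pi_k\,(g_{\zeta e}^*\Gamma)(u,v),
\qquad\zeta\in\Delta.
\end{equation}
The left side is holomorphic in $\zeta$. If $k>i+j$ it tends to zero as
$|\zeta|\to1$, so it vanishes identically. Hence the tensor $S=\Gamma(0)$
satisfies
\begin{equation}\label{vanish}
S(V_0(e),V_0(e))\subset V_0(e),\qquad
S(V_0(e),V_1(e))\subset V_1(e)\oplus V_0(e)
\end{equation}
for every minimal tripotent $e$. This reasoning applies to any map of finite
order, in particular to $F\circ g$ and $g$. By (\ref{chain}), the relations
(\ref{vanish}) therefore hold for $S=g^*\Gamma$ and all $g\in\Aut D$.

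Fix such an $S$ and a minimal tripotent $u$, and let $L=S(u,\cdot)$. If $e$
is a minimal tripotent in $V_0(u)$, then $u\in V_0(e)$, and (\ref{vanish})
says that $L$ preserves the Hermitian orthogonal complement of $e$. So $e$
is an eigenvector of the adjoint $L^*$. The eigenvalue depends continuously
on $e$ and has finitely many possible values. By Fact \ref{jordan}(d) it is
constant, and $L^*$ is a scalar $\bar\mu$ on $V_0(u)$. In other words,
$L-\mu$ maps $V$ into $T_u$. For the Lie ball we also get $S(u,u)\in\C u$,
by taking $e=\bar u$ in (\ref{vanish}).

These conclusions are invariant under linear maps preserving $\mathcal C$.
Since $D$ is homogeneous, they hold for $\Gamma(z)$ at every $z\in D$. Thus
there are scalars $\mu_z(u)$ with
\begin{equation}\label{scalar}
\Gamma(z)(u,v)-\mu_z(u)\,v\in T_u\qquad(u\in\mathcal C,\ v\in V),
\end{equation}
and for the Lie ball
\begin{equation}\label{null}
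\Gamma(z)(u,u)\in\C u\qquad(u\in\mathcal C).
\end{equation}
The proper subspace $T_u$ depends holomorphically on $u$, so $\mu_z(u)$ is
holomorphic in $(z,u)$. It is homogeneous of degree one in $u$. By Fact
\ref{jordan}(c) it defines a holomorphic one-form $\mu$ on $D$.

\vskip5pt\noindent{\it Step 2: $D$ is not a Lie ball.}
The connection $\nabla=d+\Gamma$ is the pull-back by $F$ of the standard
flat connection. Let $\nabla'=d+\Gamma'$, where
$$\Gamma'(u,v)=\Gamma(u,v)-\mu(u)v-\mu(v)u.$$
Let $H$ be the group of linear maps preserving $\mathcal C$. Its Lie algebra
$\mathfrak h$ consists of the endomorphisms $L$ with $Lw\in T_w$ for all
$w\in\mathcal C$. Since $w\in T_w$, (\ref{scalar}) shows that
$\Gamma'(v,\cdot)\in\mathfrak h$ for all $v$. Hence the curvature $R'(u,v)$
of $\nabla'$ lies in $\mathfrak h$. On the other hand, computing in the
coordinates $F$, where $\nabla$ is trivial, gives the classical formula
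$$R'(u,v)w=\rho(v,w)u-\rho(u,w)v+\bigl(\rho(v,u)-\rho(u,v)\bigr)w,$$
with $\rho(u,w)=(\nabla_u\mu)(w)+\mu(u)\mu(w)$. It follows that
$$\rho(v,w)u-\rho(u,w)v\in T_w\qquad(u,v\in V,\ w\in\mathcal C).$$
By Fact \ref{jordan}(d), $T_w$ has codimension at least two. Given
$u\notin T_w$, we can choose $v$ independent of $u$ modulo $T_w$, and we get
$\rho(u,w)=0$. These vectors $u$ span $V$, and so does $\mathcal C$. Thus
$\rho=0$.

Put $\ell=1+\mu_0(F)$. Then $\nabla d\ell=0$, so $d\log\ell$ solves the
same first order system $\nabla\mu=-\mu\otimes\mu$ as $\mu$, with the same
value at $0$. Hence $\mu=d\log\ell$ near $0$. Let $G=F/\ell$. Expanding
$\nabla d(\ell G)=0$ gives
$$d^2G(v,\cdot)=dG\circ\Gamma'(v,\cdot).$$
As $dG(0)=I$ and $\Gamma'(v,\cdot)\in\mathfrak h$, the differential $dG$
takes its values in $H$ near $0$. By Fact \ref{ochiai}, $G(z)=z^a$.
Therefore $F(z)=M(z^a)$ near $0$, where $M$ is the inverse of
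$w\mapsto w/(1+\mu_0(w))$.

It remains to check that $\|a\|\leq1$. Write $a=\sum s_je_j$ as in Fact
\ref{jordan}(a). By the identity theorem,
$$M^{-1}F(z_1e_1+z_2e_2)=
\Bigl[\,1-s_1z_1:\ z_1e_1+\frac{(1-s_1z_1)z_2}{1-s_2z_2}\,e_2\Bigr]$$
for $z_1\in\Delta$ and small $z_2$. If $s_1>1$, we may put $z_1=1/s_1$. The
right side is then independent of $z_2$, which is impossible for a local
biholomorphism. So $\|a\|\leq1$ and (3a) holds on all of $D$.

\vskip5pt\noindent{\it Step 3: $D$ is a Lie ball.}
By (\ref{null}) and Fact \ref{jordan}(c) there is a holomorphic one-form
$\nu$ with $\Gamma(u,u)=2\nu(u)u$ whenever $q(u)=0$. A quadratic form which
vanishes on this cone is a multiple of $q$. So there is a holomorphic vector
field $\eta$ such that, for constant vectors $v,w$,
\begin{equation}\label{pde}
\partial_v\partial_wF=\nu(v)\,\partial_wF+\nu(w)\,\partial_vF
+(v\cdot w)\,\partial_\eta F.
\end{equation}
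Let $u,v,w$ be non-null and mutually orthogonal for $q$. Differentiating
(\ref{pde}), we find that the coefficient of $\partial_vF$ in
$\partial_u(\partial_v\partial_wF)$ is $\partial_u\nu(w)+\nu(u)\nu(w)$,
while in $\partial_v(\partial_u\partial_wF)$ it is $2\nu(u)\nu(w)$. Hence
the bilinear form
$$\tau(u,w)=\partial_u\nu(w)-\nu(u)\nu(w)$$
vanishes on $(u,w)$. Since $n\geq3$, any orthogonal pair of non-null vectors
is part of such a triple. Consequently every non-null vector is an
eigenvector of the matrix of $\tau$, and $\tau(u,w)=\kappa\,u\cdot w$ for a
function $\kappa$.

In particular $\nu$ is closed. Write $\nu=-d\log\sigma$, so that
$d^2\sigma=-\sigma\tau$. For $f=1,F_1,\dots,F_n$, equation (\ref{pde}) now
gives
$$\partial_v\partial_w(\sigma f)=\sigma\,(\partial_\eta f-\kappa f)\;v\cdot w.$$
If $\partial_i\partial_js=\varphi\,\delta_{ij}$, then
$\partial_j\varphi=\partial_i(\partial_i\partial_js)=0$ for $i\neq j$, so
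$\varphi$ is constant and $s\in\mathcal Q$. Thus
$\sigma,\sigma F_1,\dots,\sigma F_n$ form a basis of a hyperplane
$p^\perp\subset\mathcal Q$.

Since $dF$ is invertible, no non-zero member of $p^\perp$ vanishes to second
order at a point $w\in D$. Hence $q_w\notin p^\perp$, and $p(w)\neq0$ by
(\ref{evaluation}). We may therefore take $p$ in the form (\ref{p}), and
then $F=M\circ[\,1-cq:z+qb\,]$. If $c\neq q(b)$ this is (3b). If $c=q(b)$,
then $p=(1-cq)+2b\cdot(z+qb)$, and (\ref{lieinverse}) shows that $F$ is a
projective image of $z^a$ with $a=-\bar b$. As at the end of Step 2,
$\|a\|\leq1$. This completes the proof that (2) implies (3).

\vskip5pt
Finally we show that (3) implies (1). It is enough to prove that $\Phi$ is
injective on $D$ and that each boundary point of $\Phi(D)$ in $\CP^n$ lies
on a hyperplane missing $\Phi(D)$.

Consider case (a). If $\|a\|<1$, then $z^a$ differs from $g_{-a}$ by an
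affine map, so it maps $D$ injectively onto a convex domain. For $\|a\|=1$,
the formula $(tz)^a=t\,z^{ta}$ gives the same conclusion on $tD$ for every
$t<1$, hence on $D$. A convex domain has the required hyperplanes, the
hyperplane at infinity serving for the boundary points at infinity.

Consider case (b), with $p$ as in (\ref{p}). Since $(p,p)\neq0$ and
$(q_w,q_w)=0$, no $q_w$ is a multiple of $p$. So the members of $p^\perp$
have no common zero and $\Phi:\C^n\to\CP^n$ is holomorphic. Suppose that
$\Phi(z)=\Phi(z')$ for distinct $z,z'\in D$. By (\ref{evaluation}), $p$ is a
linear combination of $q_z$ and $q_{z'}$. But these two polynomials have a
common zero in $D$. Indeed, this assertion is invariant under $\Aut D$, and
for $z=0$, $z'=s_1e_1+s_2e_2$ the point $s_1e_1$ is a common zero. As $p$
has no zero in $D$, the map $\Phi$ is injective.

A boundary point of $\Phi(D)$ has the form $\Phi(e+se')$, where
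$0\leq s\leq1$ and $e,e'$ are orthogonal minimal tripotents. Here
$e'=\omega\bar e$ with $|\omega|=1$. For $|t|\leq1$ the polynomial
$$h^t(z)=N(z,e+\bar te')=1-2\bar\omega\,z\cdot(e'+te)+t\bar\omega\,q(z)$$
has no zero in $D$ and vanishes at $e+se'$. With $\alpha=1+2b\cdot e$ and
$\beta=2b\cdot e'+c\omega$, we have
$$p(e+\zeta e')=\alpha+\beta\zeta,\qquad
(h^t,p)=-2\bar\omega\,(\alpha t+\beta).$$
The first function is the limit as $\lambda\uparrow1$ of the functions
$p(\lambda(e+\zeta e'))$, which have no zeros in $\Delta$. By Hurwitz's
theorem $|\beta|\leq|\alpha|$. So there is a $t$ with $|t|\leq1$ and
$h^t\in p^\perp$. This $h^t$ defines a hyperplane through $\Phi(e+se')$
which misses $\Phi(D)$. \hfill\qed

\vskip10pt

\begin{example}\label{lie}
Let $D$ be a Lie ball, let $0<|c|<1$, and put
$$F(z)=\frac{z}{1-c\,q(z)},\qquad\Omega=F(D).$$
This is case (3b) with $p=1+cq$, so $\Omega$ is a bounded, weakly linearly
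convex realization of $D$. As a rational map $F$ has degree two: it
identifies $z$ with $-z/(c\,q(z))$. By \cite{MT} every biholomorphism of $D$
onto a convex domain is birational. Hence $\Omega$ is not projectively
equivalent to a convex domain.

Nevertheless $\Omega$ is $\C$-convex. A bounded domain in $\C^n$, $n\geq2$,
is $\C$-convex if the hyperplanes which miss it and pass through any given
boundary point form a non-empty connected set \cite[Theorem 2.5.2]{APS}. The
map $F$ is injective and holomorphic on the neighborhood $\{|cq|<1\}$ of
$\overline D$. Let $w=e+se'\in\partial D$ as above. If $s<1$, then
$\partial D$ is smooth at $w$, so there is only one such hyperplane through
$F(w)$.

If $s=1$, we must consider the $h\in p^\perp\cap q_w^\perp$ with no zero in
$D$. A Cayley transform takes $D$ to a convex tube $\mathcal T$ and takes
$[q_w]$ to the class of the constant polynomial $1$. Because
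$(p,q_w)\neq0$, it takes $p$ to a multiple of $q_{w'}+\mathrm{const}$ for
some $w'\in\C^n$. It therefore takes $p^\perp\cap q_w^\perp$ to the space of
affine functions vanishing at $w'$. Those with no zero in $\mathcal T$ are
the non-zero multiples of those with positive real part on $\mathcal T$. The
latter form a convex set, which proves connectedness.
\end{example}

\begin{example}\label{rankone}
The hypotheses on $D$ are needed. If $h:\C^n\to\C^n$ is any entire map and
$\varepsilon$ is small, then $z+\varepsilon h(z)$ maps the unit ball
biholomorphically onto a convex domain. Any product of simply connected
proper subdomains of $\C$ is a linearly convex realization of the polydisc.
Corollary \ref{injective} fails as well. The map
$F(z)=(e^{4z_1},z_2,\dots,z_n)$ is not injective on the ball or on the
polydisc, but it has finite order on both. For the polydisc this is checked
one variable at a time. For the ball it follows from (\ref{weights}),
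because $\Gamma_F$ is constant and $V_0(e)=0$.
\end{example}

\begin{example}\label{quadric}
Let $D$ be as in Theorem \ref{main} and let $u,e$ be orthogonal minimal
tripotents. Choose a linear form $\lambda$ with $\lambda(u)=1$ and
$\lambda(e)=0$. Then $F(z)=z+\lambda(z)^2e$ is an automorphism of $\C^n$
with quadratic inverse. So each boundary point of $F(D)$ lies on a
hypersurface of degree at most two which misses $F(D)$. However,
$\Gamma_F(0)(u,u)=2e$ violates (\ref{vanish}), and $F$ satisfies none of the
conditions of Theorem \ref{main}.
\end{example}

\section{The compactness proof}

We now prove Theorem \ref{koebe}. After a dilation we may assume that $U$
contains the closed Euclidean unit ball. Let $F:U\to\Omega$ be a
biholomorphism onto a weakly linearly convex domain. We are free to follow
$F$ by affine maps, and we begin by arranging that $F(0)=0$.

Let $E(\Omega)$ be the set of affine functions $\ell$ on $\C^n$ with
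$\ell(0)=1$ and no zero in $\Omega$. It is bounded because $\Omega$ is open,
and it is closed by Hurwitz's theorem. Each boundary point of $\Omega$ is a
zero of some member of $E(\Omega)$. This has the following consequence.

\vskip5pt
\noindent$(*)$ {\it A connected set which contains $0$, and on which no
member of $E(\Omega)$ has a zero, lies in $\Omega$.}
\vskip5pt

The linear parts of the members of $E(\Omega)$ span the dual of $\C^n$.
Otherwise $(*)$ would give a complex line in $\Omega$, on which the bounded
map $F^{-1}$ would be constant. Choose $\ell_1,\dots,\ell_n\in E(\Omega)$
whose linear parts have determinant of maximal modulus, and make a linear
change of coordinates so that $\ell_i=1+w_i$. Put $\ell_0=1$. By maximality
and Cramer's rule, the coefficients of every member of $E(\Omega)$ have
modulus at most one. So $\Omega\supset\{\sum|w_i|<1\}$ by $(*)$. The Cauchy
estimates for $F^{-1}$ give
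\begin{equation}\label{cauchy}
\|dF(0)^{-1}\|\leq C_0,\qquad|\det dF(0)|\geq1/C_0,
\end{equation}
with $C_0$ depending only on $U$.

Let $F_k:U\to\Omega_k$ be any sequence of maps normalized in this way. We
will find a subsequence which is uniformly bounded on $|z|\leq\frac14$.
Along it $d^2F_k(0)$ is bounded, and so is $\Gamma_{F_k}(0)$ by
(\ref{cauchy}). This will prove the theorem.

Passing to a subsequence, we may assume that the sets $E(\Omega_k)$ converge
in the Hausdorff metric to a compact set $E$. Every affine function can be
written uniquely as $\ell=\sum_{i=0}^nx_i\ell_i$. We call
$\{i:x_i\neq0\}$ its {\it support}. For $\ell\in E$ we have $\sum x_i=1$.

\begin{lemma}\label{circle}
For every partition of $\{0,\dots,n\}$ into non-empty sets $I$ and $I'$,
some member of $E$ has support meeting both $I$ and $I'$.
\end{lemma}

\begin{proof}
Suppose not, and assume that $0\in I$. Define a loop through the origin by
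$w_j(\theta)=e^{\sqrt{-1}\theta}-1$ for $j\in I'$ and $w_j(\theta)=0$
otherwise. On this loop $\ell_j=1$ for $j\in I$ and
$\ell_j=e^{\sqrt{-1}\theta}$ for $j\in I'$. Each member of $E$ is supported
in $I$ or in $I'$, so it has modulus one on the loop. Hence for large $k$ no
member of $E(\Omega_k)$ has a zero there, and the loop lies in $\Omega_k$ by
$(*)$. For $j\in I'$, the function $\ell_j$ has no zero in $\Omega_k$ and
has winding number one along the loop. This is impossible, because
$\Omega_k$ is simply connected.
\end{proof}

Choose $\ell_{n+1},\dots,\ell_m\in E$, one for each partition in Lemma
\ref{circle}. Form a graph on $\{0,\dots,m\}$ by joining each $j>n$ to every
$i$ in the support of $\ell_j$. By construction this graph is connected. Let
$\mathcal B$ be the collection of sets $B\subset\{0,\dots,m\}$ for which
$(\ell_j)_{j\in B}$ is a basis of the space of affine functions.

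\begin{lemma}\label{bases}
There are numbers $\omega_0,\dots,\omega_m\geq0$ and $\varepsilon>0$ such
that
$$\min_{B\in\mathcal B}\sum_{j\in B}h_j\ \leq\
\sum_{j=0}^m\omega_jh_j-\varepsilon\max_j|h_j|$$
for all real $h_0,\dots,h_m$ with $h_0=0$.
\end{lemma}

\begin{proof}
Let $\omega_j$ be the proportion of the sets in $\mathcal B$ which contain
$j$. Then $\sum\omega_jh_j$ is the average of the sums $\sum_{j\in B}h_j$.
Let $\delta$ be the difference between the largest and the smallest of these
sums. The average exceeds the smallest sum by at least
$\delta/|\mathcal B|$. If $j>n$ and $i$ is in the support of $\ell_j$, then
$\mathcal B$ contains both $\{0,\dots,n\}$ and the set obtained from it by
replacing $i$ with $j$. Thus $|h_j-h_i|\leq\delta$ along every edge of the
graph, and $\max|h_j|\leq m\delta$. Take $\varepsilon=1/(m|\mathcal B|)$.
\end{proof}

Choose $\ell_j^k\in E(\Omega_k)$ converging to $\ell_j$, with
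$\ell_j^k=\ell_j$ for $j\leq n$. Fix a large $k$, and let $C$ denote
constants independent of $k$. Put
$$u_j=\ell_j^k\circ F_k,\qquad h_j=\log|u_j|,\qquad J=\det dF_k .$$
The functions $u_j$ have no zeros in $U$ and equal $1$ at the origin. So
each $h_j$ is harmonic with $h_j(0)=0$, and $h_0\equiv0$. Let $T(s)$ be the
mean of $\max_j|h_j|$ over the sphere $|z|=s$. This integrand is continuous
and subharmonic, so $T$ is continuous and non-decreasing on $[0,1]$. The
interior gradient estimate for harmonic functions gives, for
$|z|\leq s<t\leq1$,
\begin{equation}\label{gradient}
|\nabla h_j(z)|\leq\frac{C}{(t-s)^{2n+1}}\int_{|y|<t}|h_j|
\leq\frac{C\,T(t)}{(t-s)^{2n+1}}.
\end{equation}

\begin{lemma}\label{smt}
For $0\leq s<t\leq1$ we have
$$T(s)\leq C\Bigl(1+\log^+T(t)+\log\frac1{t-s}\Bigr).$$
\end{lemma}

\begin{proof}
Let $B\in\mathcal B$, and let $d_B^k$ be the determinant of
$(\ell_j^k)_{j\in B}$ in the basis $1,w_1,\dots,w_n$. It has a non-zero limit
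as $k\to\infty$. The matrix with rows
$(u_j,\partial_1u_j,\dots,\partial_nu_j)$, $j\in B$, has determinant
$d_B^kJ$. Dividing each row by its first entry, we obtain
$$d_B^k\,J=\prod_{j\in B}u_j\cdot
\det\Bigl(1,\frac{\partial_1u_j}{u_j},\dots,
\frac{\partial_nu_j}{u_j}\Bigr)_{j\in B}.$$
Since $|\partial_iu_j/u_j|\leq|\nabla h_j|$, this yields
$$\log|J|\leq C+\sum_{j\in B}h_j+n\log^+\max_j|\nabla h_j|.$$
At each point we choose the set $B$ for which the sum is smallest. Lemma
\ref{bases} gives
$$\varepsilon\max_j|h_j|\leq C-\log|J|+\sum_j\omega_jh_j
+n\log^+\max_j|\nabla h_j|.$$
Now average over $|z|=s$. The mean of the harmonic function $\log|J|$ is
$\log|J(0)|$, which is at least $-\log C_0$ by (\ref{cauchy}). Each $h_j$
has mean zero, and the last term is estimated by (\ref{gradient}).
\end{proof}

Let $K$ be the maximum of $(1-s)T(s)$ on $[0,1]$. It is attained at some
$s<1$. For $t=(1+s)/2$ we have $T(t)\leq2K/(1-s)$, and Lemma \ref{smt} gives
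$$K\leq C(1-s)\Bigl(1+\log^+K+2\log\frac2{1-s}\Bigr)\leq C(1+\log^+K).$$
So $K$ is bounded independently of $k$, and the same is true of
$T(\frac12)\leq2K$. By (\ref{gradient}), the functions $h_j$ are uniformly
bounded on $|z|\leq\frac14$. The components of $F_k$ are
$u_1-1,\dots,u_n-1$, so the maps $F_k$ are uniformly bounded there. This
proves Theorem \ref{koebe}, and with it Theorem \ref{main}. \qed

\end{document}
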